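\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\N}{\mathcal N}
\newcommand{\X}{\mathfrak X}

\title{Sharp bounds for the number of small values of a sparse binary form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be an irreducible integral binary form of degree $n\ge3$ with $s+1$ nonzero coefficients, discriminant $D$ and height $H$. We show that $|F(x,y)|\le h$ has $O(s)$ primitive solutions whenever $h\le|D|^{1/(2n)}$. More generally, for $h\le |D|^{(1-\varepsilon)/(2n-2)}$ the largest possible number of primitive solutions has exact order $s(1+\log(1/\varepsilon)/\log n)$. We also settle the conjecture of Mueller and Schmidt on the range $h\le H^{1-s/n-\rho}$. It holds for $n\ge 2s$, where we find the best bound up to an absolute constant, and it fails for $s<n<2s$.
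\end{abstract}
\maketitle

\section{Introduction and statements of the results}

Consider a binary form
\begin{equation}\label{F}
F(x,y)=\sum_{i=0}^s a_ix^{n_i}y^{n-n_i},\qquad 0=n_0<n_1<\dots<n_s=n,
\end{equation}
with $a_i\in\mathbb Z$ and $n\ge3$. We always assume that $F$ is irreducible over $\mathbb Q$. For a real number $h\ge1$, the Thue inequality
\begin{equation}\label{Tin}
1\le|F(x,y)|\le h
\end{equation}
has finitely many integer solutions. We ask how large $h$ can be before the number of primitive solutions is no longer controlled by $s$, and how this number grows as $h$ approaches that limit.

\medskip\noindent
\textbf{Definition of $\N(F,h)$.} A solution $(x,y)\in\mathbb Z^2$ of \eqref{Tin} is \emph{primitive} if $\gcd(x,y)=1$. We write $\N(F,h)$ for the number of primitive solutions, identifying $(x,y)$ with $(-x,-y)$.
\medskip

Except in Section \ref{secex}, all implied constants are absolute. We put $\log^+t=\max(0,\log t)$. Let $D$ be the discriminant of $F$, and let
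$$
\Delta=|D|^{\frac1{2(n-1)}},\qquad H=\max_i|a_i|.
$$

\begin{thm}\label{thmD}
Let $F$ be as in \eqref{F}.

(i) For every $h\ge1$,
$$
\N(F,h)\ll \Big(\frac h\Delta\Big)^{2/n}+s+\frac{s}{\log n}\log\Big(1+\frac{\log h}{n+\log^+(\Delta/h)}\Big).
$$

(ii) If $0<\varepsilon<1$ and $h\le\Delta^{1-\varepsilon}$, then
\begin{equation}\label{bD}
\N(F,h)\ll s\Big(1+\frac{\log(1/\varepsilon)}{\log n}\Big).
\end{equation}
In particular, $\N(F,h)\ll s$ whenever $h\le|D|^{1/(2n)}$.

(iii) For all $n\ge3$, $1\le s\le n$ and $0<\varepsilon<1$, the bound \eqref{bD} is attained, up to an absolute constant, by some $F$ with exactly $s+1$ nonzero coefficients and some $h\le\Delta^{1-\varepsilon}$.
\end{thm}

\begin{thm}\label{thmH}
Let $s<n$, $0<\rho<1-s/n$ and $\beta=n/s-2$. Consider the forms \eqref{F} and the numbers $h$ with
\begin{equation}\label{rangeH}
1\le h\le H^{1-\frac sn-\rho}.
\end{equation}

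(i) If $n\ge2s$, then
\begin{equation}\label{bH}
\N(F,h)\ll s\Big(1+\frac{\log(1/\rho)}{\log n}\Big)+\frac1\beta\log\Big(1+\frac\beta\rho\Big),
\end{equation}
where the last term means $1/\rho$ if $\beta=0$. In particular,
$$\N(F,h)\ll s\log(2/\rho)+1/\rho.$$

(ii) For all $n\ge 2s$ and all $\rho$, the bound \eqref{bH} is attained up to an absolute constant.

(iii) If $s<n<2s$ and $\rho<\frac{(n-s)(2s-n)}{2ns}$ are fixed, then $\N(F,h)$ is unbounded.
\end{thm}

Our last theorem locates the threshold for each individual form. Let $M^*$ be the least Mahler measure of a form that is $\mathrm{GL}_2(\mathbb Z)$-equivalent to $F$.

\begin{thm}\label{thmM}
Let $F$ be as in \eqref{F}. If $0<\varepsilon<1$ and $h\le (M^*)^{1-\varepsilon}$, then
$$
\N(F,h)\ll s\Big(1+\frac{\log(1/\varepsilon)}{\log n}\Big)+e^{52/\varepsilon}.
$$
The last term may be replaced by $1/\varepsilon$ if also $h\le e^{-26n}M^*$. On the other hand, $\N(F,h)\gg(h/M^*)^{2/n}$ for all $h\ge M^*$.
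\end{thm}

The study of \eqref{Tin} in terms of $s$ was begun, for general $s$, by Schmidt \cite{S87}, who proved the bound $\ll\sqrt{ns}\,h^{2/n}(1+\log h^{1/n})$. Mueller and Schmidt \cite{MS88} replaced $\sqrt{ns}$ by $s^2$. For arbitrary forms and $h$ small in terms of $D$, bounds linear in $n$ are due to Stewart \cite{Ste}, Gy\H{o}ry \cite{Gyo} and Akhtari \cite{Akh}.

Our starting point is the main theorem of Akhtari and Bengoechea \cite[Theorem 1.1]{AB}. Under the hypothesis
$$
h<\frac{|D|^{\frac1{8(n-1)}}}{(3n^{800\log^2n})^{n/2}(ns)^{2s+n}},
$$
it gives $\N(F,h)\ll s\log 2s$, and $\N(F,h)\ll s$ if $n\ge s^2$. Their second theorem gives $\ll\sqrt{ns}$ in a range contained in $h\le|D|^{1/(4(n-1))}$. Later Bengoechea \cite{Ben} obtained the bound $\ll c(s)+\log^3n$ for $n\ge3s$ and $h\le|D|^{2/(5(n-1))}$. Here $c(s)=s$ if $n\ge s^4$ and $c(s)\ge s\log s$ otherwise, and the term $\log^3n$ can be dropped when $|D|$ is large. In her estimate for general $h$, the quantity $(h/\Delta)^{2/n}$ is multiplied by $c(s)(1+\log h^{1/n})+\log^3n$.

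Theorem \ref{thmD} is linear in $s$ with no condition on $n$, $s$ or the size of $D$, and it allows every exponent of $|D|$ below $1/(2(n-1))$. By part (iii), no bound depending only on $n$ and $s$ holds at that exponent.

After treating binomials and trinomials \cite{Mu,MS87}, Mueller and Schmidt \cite{MS88} conjectured that $\N(F,h)$ is bounded in terms of $s$ and $\rho$ in the range \eqref{rangeH}. We take the conjecture as it is stated in \cite[Section 1]{AB}, with no further condition relating $n$ and $s$. Theorem \ref{thmH} shows that it is true exactly when $n\ge2s$. We do not determine the exponent that should replace $1-s/n$ when $n<2s$, and we do not claim that the term $e^{52/\varepsilon}$ in Theorem \ref{thmM} is optimal.

We use two ideas of Bombieri and Schmidt \cite{BS}: each solution produces an equivalent form, whose Mahler measure cannot be small, and gap principles can be summed over the roots. From \cite{S87,MS88} we take the idea of exploiting the small number of real zeros of $ff'$, where $f(z)=F(z,1)$. In \cite{MS88,AB,Ben} the solutions are attached to $O(s)$ selected roots of $f$, at the cost of a factor $n^{800\log^2n}$. We attach them to the real zeros of $ff'$ themselves. We also measure the size of a solution by a local Mahler measure of $f$ at $x/y$. This size grows by a power of $n$ from one solution to the next, unless many roots cluster near $x/y$, and the solutions near such clusters can be counted by averaging over the roots.

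Section \ref{secprel} collects the tools. Section \ref{secstrat} divides the solutions into small, medium and large ones and reduces the upper bounds to three propositions. These are proved in Sections \ref{secsmall}, \ref{secmed} and \ref{seclarge}. Section \ref{secex} contains the constructions.

\section{Preliminaries}\label{secprel}

\subsection{Discriminant, Mahler measure and equivalent forms}
Write $f(z)=F(z,1)=a_s\prod_{i=1}^n(z-\alpha_i)$. Then
$$
D=a_s^{2n-2}\prod_{i<j}(\alpha_i-\alpha_j)^2,\qquad M=M(F)=|a_s|\prod_{i=1}^n\max(1,|\alpha_i|),
$$
and $|D|\ge1$. More generally, the form $\prod(u_ix+v_iy)$ has Mahler measure $\prod\max(|u_i|,|v_i|)$. By Jensen's formula, the Mahler measure of a polynomial is at most the sum of the absolute values of its coefficients. Thus $M\le(s+1)H\le2^nH$.

A substitution from $\mathrm{GL}_2(\mathbb Z)$ preserves $\N(F,h)$, $D$ and $M^*$. Interchanging $x$ and $y$ also preserves $s$, $H$ and $M$.

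Let $\mathcal Z$ be the set of real zeros of $ff'$. By Descartes' rule of signs, $f$ has at most $2s$ real zeros and $|\mathcal Z|\le4s$.

\subsection{Local Mahler measures}
For $\xi\in\mathbb C$ and $r>0$, put
$$
m(\xi,r)=\frac1n\log M\big(f(\xi+rz)\big)=\frac1n\log\Big(|a_s|\prod_{i=1}^n\max(|\xi-\alpha_i|,r)\Big).
$$
Comparing the products factor by factor, we get
\begin{equation}\label{move}
\frac1n\log|f(\xi)|\le m(\xi,r),\qquad |m(\xi,r)-m(\xi',r)|\le\log\Big(1+\frac{|\xi-\xi'|}r\Big).
\end{equation}
For $T>0$, put
\begin{equation}\label{G}
G(\xi,r;T)=m(\xi,r)-m(\xi,re^{-T})=\frac1n\sum_{i=1}^n\min\Big(T,\log^+\frac r{|\xi-\alpha_i|}\Big).
\end{equation}
The last expression shows that $G$ is nondecreasing in $r$ and that $G/T$ is nonincreasing in $T$.

\begin{lemma}\label{interval}
If $I$ is a closed real interval of length $r$ and $\xi\in I$, then
$$\max_I\frac1n\log|f|\ge m(\xi,r)-3.$$
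\end{lemma}

\begin{proof}
For any $\alpha\in\mathbb C$, the mean of $\log|t-\alpha|$ over $t\in I$ is at least $\log(r/(2e))$. If $|\xi-\alpha|\ge2r$, it is also at least $\log(|\xi-\alpha|/2)$. So it is always at least $\log\max(|\xi-\alpha|,r)-\log(4e)$. Now sum over the roots.
\end{proof}

Put $W(\xi)=\max_i|a_i||\xi|^{n_i}$. Inequality \eqref{tur1} below is a version for real exponents of Tur\'an's first main theorem on power sums \cite{Tur}.

\begin{lemma}\label{turan}
Let $\xi$ be real and $0<r\le|\xi|$. Let $I=[\xi,\xi+r]$ if $\xi>0$, and $I=[\xi-r,\xi]$ if $\xi<0$. Then
\begin{align}
W(\xi)&\le(32|\xi|/r)^s\max_I|f|,\label{tur1}\\
m(\xi,r)&\ge\frac1n\log W(\xi)-\frac sn\log\frac{|\xi|}r-\log64,\label{tur2}\\
G(\xi,r;T)&\le\frac snT+6\qquad(T>0).\label{tur3}
\end{align}
\end{lemma}

\begin{proof}
We may suppose $\xi>0$. Put $\ell=\log(1+r/\xi)$ and $q=e^{\ell/s}$, so that $(r/\xi)\log2\le\ell<1$. Fix $i$ and write $\prod_{j\ne i}(z-q^{n_j})=\sum_{k=0}^sc_kz^k$. Then
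$$
\sum_{k=0}^sc_kf(\xi q^k)=a_i\xi^{n_i}\prod_{j\ne i}(q^{n_i}-q^{n_j}),\qquad \sum_{k=0}^s|c_k|=\prod_{j\ne i}(1+q^{n_j}),
$$
and all the points $\xi q^k$ lie in $I$. Since $|n_i-n_j|\ge|i-j|$, and $1-e^{-u}\ge u/2$ for $0\le u\le1$, we have
$$
\prod_{j\ne i}\frac{1+q^{n_j}}{|q^{n_i}-q^{n_j}|}\le\prod_{j\ne i}\frac2{1-q^{-|i-j|}}\le\frac{(4s/\ell)^s}{i!\,(s-i)!}\le\Big(\frac{8e}\ell\Big)^s\le\Big(\frac{32\xi}r\Big)^s.
$$
This proves \eqref{tur1}. Then \eqref{tur2} follows, because $\frac1n\log|f|\le m(\xi,r)+\log2$ on $I$ by \eqref{move}. Finally,
$$
m(\xi,\xi)\le m(0,\xi)+\log2\le\frac1n\log\big((s+1)W(\xi)\big)+\log2\le\frac1n\log W(\xi)+\log4.
$$
Applying \eqref{tur2} with radius $\xi e^{-T}$, we get $G(\xi,r;T)\le G(\xi,\xi;T)\le sT/n+\log256$.
\end{proof}

Put $\delta=\frac1n\log\Delta\ge0$ and $\varphi(\xi,r)=m(\xi,r)-\frac12\log r$.

\begin{lemma}\label{disc}
For $\xi\in\mathbb C$ and $r,r'>0$, we have $\varphi(\xi,r)\ge\delta-\frac12\log2$ and
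$$
|\log(r/r')|\le12\big(\varphi(\xi,r)+\varphi(\xi,r')-2\delta+\log2\big).
$$
\end{lemma}

\begin{proof}
Let $t=\log r$, $t'=\log r'$ and $t_i=\log|\xi-\alpha_i|$; at most one $t_i$ is $-\infty$. Let $J_{ij}$ be the interval with endpoints $t_i,t_j$. We have $\log|\alpha_i-\alpha_j|\le\max(t_i,t_j)+\log2$ and
$$
\max(t_i,t)+\max(t_j,t)-t-\max(t_i,t_j)=\operatorname{dist}(t,J_{ij}).
$$
Summing over $i<j$ gives
$$
n(n-1)\Big(\varphi(\xi,r)-\delta+\frac12\log2\Big)\ge\sum_{i<j}\operatorname{dist}(t,J_{ij})\ge0,
$$
and likewise for $r'$. Among any three of the $t_i$, two lie on the same side of $(t+t')/2$. As $n\ge3$, at least a third of all pairs have this property. Each such pair satisfies $\operatorname{dist}(t,J_{ij})+\operatorname{dist}(t',J_{ij})\ge|t-t'|/2$. Adding the inequalities for $r$ and $r'$ completes the proof.
\end{proof}

\subsection{Two results from the literature}

\begin{prop}[Bean \cite{Bean}]\label{bean}
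The area of $\{(x,y)\in\mathbb R^2:|F(x,y)|\le1\}$ is at most $16|D|^{-1/(n(n-1))}=16\Delta^{-2/n}$.
\end{prop}

The second is the Thue--Siegel principle of Bombieri and Mueller \cite{BM}, in the form used in \cite{BS}; see also \cite{Ste}.

\begin{prop}\label{TS}
Let $0<t<\sqrt{2/n}$ and $\sqrt{2-nt^2}<\tau<t$. Put
$$
\nu=\frac2{t-\tau},\qquad B=\frac{t^2}{2-nt^2}\Big(\log M+\frac n2\Big),\qquad\gamma=\frac{nt^2+\tau^2-2}{n-1},
$$
and suppose $\nu<n$. Let $\alpha$ be a root of $f$, and let $x_1/y_1$, $x_2/y_2$ be reduced fractions with
$$
|\alpha-x_j/y_j|<(4e^BX_j)^{-\nu},\qquad X_j=\max(|x_j|,|y_j|).
$$
Then $\log(4e^BX_2)\le\gamma^{-1}\log(4e^BX_1)$.
\end{prop}

\section{Strategy, outline and definitions}\label{secstrat}

In proving the upper bounds we may assume that
\begin{equation}\label{stand}
n\ge2s\qquad\text{or}\qquad M=M^*.
\end{equation}
In Theorem \ref{thmH}(i) this is part of the hypothesis. In Theorems \ref{thmD} and \ref{thmM}, if $n<2s$ we replace $F$ by an equivalent form of least Mahler measure, and $s$ by $n$. This at most doubles the bounds to be proved.

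\medskip\noindent
\textbf{Definition of $\X$ and $\psi$.} Let $\X$ be the set of primitive solutions $v=(x,y)$ of \eqref{Tin} with $|x|\ge y>0$. Put $\lambda=\frac1n\log h$, and for $v\in\X$ put
$$
\xi_v=\frac xy,\qquad r_v=\frac1{2y^2},\qquad\psi(v)=m(\xi_v,r_v)+\log y-\lambda.
$$
We write $v'=(x',y')$ for a second element of $\X$.
\medskip

At most two primitive solutions have $xy=0$, and we may interchange $x$ and $y$. So it is enough to bound $|\X|$, and we assume $\X\neq\emptyset$. Note that
\begin{equation}\label{psiphi}
\psi(v)=\varphi(\xi_v,r_v)-\lambda-\tfrac12\log2.
\end{equation}

\begin{lemma}\label{lower}
Every $v\in\X$ satisfies
\begin{align}
\psi(v)&\ge\delta-\lambda-1,\label{lowD}\\
\psi(v)&\ge\frac1n\log M^*-\lambda-2,\label{lowM}\\
\psi(v)&\ge\frac1n\log H^{1-s/n}-\lambda+\Big(1-\frac{2s}n\Big)\log y-5.\label{lowH}
\end{align}
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{psiphi} and Lemma \ref{disc}. For the second, choose integers $p,q$ with $xq-yp=1$ and $|q|\le y$. Then
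$$
|p-\alpha_iq|\le|x-\alpha_iy|+1/y\le3y\max(|\xi_v-\alpha_i|,r_v).
$$
So the equivalent form $F(xX+pY,yX+qY)$ has Mahler measure at most $(3y)^ne^{nm(\xi_v,r_v)}$, which gives \eqref{lowM}. Finally, for $|\xi|\ge1$,
\begin{equation}\label{WH}
W(\xi)\ge\max(H,|\xi|^n)\ge H^{1-s/n}|\xi|^s,
\end{equation}
and \eqref{lowH} follows from \eqref{tur2}.
\end{proof}

Some estimates improve under the condition
\begin{equation}\label{condH}
n\ge2s\qquad\text{and}\qquad h\le H^{1-s/n}.
\end{equation}

\noindent
\textbf{Definition of $\Lambda$ and of nearness.} Let $E=\max(0,\lambda-\delta)\le\lambda$ and $\beta=n/s-2$. For $U\ge1$, put $\Lambda(U)=\min(E,U/\beta)$ if \eqref{condH} holds and $\beta>0$. In all other cases put $\Lambda(U)=E$. We say that $\zeta\in\mathbb C$ and $v\in\X$ are \emph{near} each other if $|\zeta-\xi_v|\le70/y^2$.

\begin{lemma}\label{diam}
Let $U\ge1$. If $v,v'\in\X$ are near the same point $\zeta$ and $\psi(v),\psi(v')\le U$, then $|\log(y'/y)|\ll U+\Lambda(U)$.
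\end{lemma}

\begin{proof}
By \eqref{move} and \eqref{psiphi}, both $\varphi(\zeta,r_v)$ and $\varphi(\zeta,r_{v'})$ are at most $U+\lambda+O(1)$. Lemma \ref{disc} gives $|\log(y'/y)|\ll U+E$. If \eqref{condH} holds and $\beta>0$, then by \eqref{lowH} both $\log y$ and $\log y'$ lie between $0$ and $(U+5)(1+2/\beta)$.
\end{proof}

\begin{lemma}\label{gap}
Let $v,v'\in\X$ be distinct, with $y\le y'$. If $\zeta\in\mathbb C$ and $|\zeta-\xi_{v'}|\le r_{v'}$, then $|\zeta-\xi_v|\ge r_vy/y'$.
\end{lemma}

\begin{proof}
We have $|\zeta-\xi_v|\ge\frac1{yy'}-\frac1{2y'^2}\ge\frac1{2yy'}$.
\end{proof}

\noindent
\textbf{Definition of small, medium and large solutions.} Put
$$
L=1+\lambda+\frac1n\log M,\qquad P=\max\big(24,\ \min_{v\in\X}\psi(v)\big).
$$
We call $v\in\X$
$$
\begin{array}{lll}
\text{small}&\text{if}&\log|x|<2000n^2L\ \text{ and }\ \psi(v)<24,\\
\text{medium}&\text{if}&\log|x|<2000n^2L\ \text{ and }\ \psi(v)\ge24,\\
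\text{large}&\text{if}&\log|x|\ge2000n^2L.
\end{array}
$$

\begin{prop}\label{psmall}
The number of small solutions is $\ll(h/\Delta)^{2/n}$. Under \eqref{condH} it is also $\ll s+\Lambda(24)$.
\end{prop}

\begin{prop}\label{pmed}
Under \eqref{stand}, the number of medium solutions is
$$
\ll s\Big(1+\frac{\log(1+\lambda/P)}{\log n}\Big)+\Sigma,\qquad\text{where}\quad\Sigma=\sum_{j\ge0}\frac{\Lambda(2^jP)}{2^jP}\le\frac{2E}P.
$$
\end{prop}

\begin{prop}\label{plarge}
The number of large solutions is $\ll s$.
\end{prop}

We now deduce the upper bounds from these propositions.

\begin{proof}[Proof of Theorem \ref{thmD}(i) and (ii)]
We have $\Sigma\le E\le e^{2(\lambda-\delta)}=(h/\Delta)^{2/n}$. By \eqref{lowD}, $nP\gg n+\log^+(\Delta/h)$. This gives (i). If $h\le\Delta^{1-\varepsilon}$, then $\log h\le(1/\varepsilon-1)\log(\Delta/h)$, and \eqref{bD} follows. The last assertion of (ii) is the case $\varepsilon=1/n$.
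\end{proof}

\begin{proof}[Proof of Theorem \ref{thmH}(i)]
Condition \eqref{condH} holds, and $\log(H^{1-s/n}/h)\ge\rho\log H\ge\rho\log h$. By \eqref{lowH}, $\rho\lambda\le P+5$, so $E/P\le\lambda/P\le2/\rho$. Therefore
$$
\Sigma\le\sum_{j\ge0}\min\Big(\frac{2^{1-j}}\rho,\frac1\beta\Big)\ll\frac1\beta\log\Big(1+\frac\beta\rho\Big).
$$
Indeed, the sum is $\ll1/\rho$ if $\beta\le\rho$, and it is $\ll\beta^{-1}(1+\log(\beta/\rho))$ if $\beta>\rho$. If a small solution exists, then $P=24$ and $\Lambda(24)\le24\Sigma$. The three propositions now give \eqref{bH}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmM}]
By \eqref{lowM}, $\psi\ge\varepsilon\lambda-2$ on $\X$. Hence $\lambda/P\le2/\varepsilon$ and $\Sigma\le4/\varepsilon$. If a small solution exists, then $\lambda<26/\varepsilon$, so $(h/\Delta)^{2/n}\le e^{52/\varepsilon}$. If $h\le e^{-26n}M^*$, there are no small solutions, again by \eqref{lowM}.

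For the lower bound, pass to an equivalent form with $M=M^*$. Then $|F(x,y)|\le M^*(|x|+|y|)^n$, so every coprime pair with $|x|+|y|\le(h/M^*)^{1/n}$ is a solution.
\end{proof}

\section{Small solutions, proof of Proposition \ref{psmall}}\label{secsmall}

To a small solution $v$ we attach the region
$$
R_v=\Big\{(X,Y)\in\mathbb R^2:\ \frac y2<Y<y,\ \Big|\frac XY-\xi_v\Big|<\frac1{4y^2}\Big\},
$$
of area $3/16$. If $R_v$ meets $R_{v'}$ and $y\le y'$, then $y'<2y$ and $|\xi_v-\xi_{v'}|<1/(2y^2)<1/(yy')$, so $v=v'$. By \eqref{move}, on $R_v$ we have
$$
|F(X,Y)|\le(2y)^ne^{nm(\xi_v,r_v)}=(2e^{\psi(v)})^nh\le(2e^{24})^nh.
$$
The first assertion now follows from Proposition \ref{bean} and homogeneity.

For the rest of this section assume \eqref{condH}. The next lemma plays the role of \cite[Lemma 17]{MS88}, but with an absolute constant.

\begin{lemma}
For each $v\in\X$ there is $\zeta_v\in\mathcal Z\cup\{\pm1\}$ with $|\zeta_v-\xi_v|\le66/y^2$.
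\end{lemma}

\begin{proof}
Suppose not. By symmetry we may take $\xi_v\ge1$. With $r=33/y^2$, we have $\xi_v>1+2r$, and $|f|$ is monotonic on $[\xi_v-r,\xi_v+r]$. So $|f|\le|f(\xi_v)|\le hy^{-n}$ on $[\xi,\xi+r]$, for $\xi=\xi_v$ or for $\xi=\xi_v-r$. In both cases $\xi>1+r$. By \eqref{WH} and \eqref{tur1},
$$
H^{1-s/n}\xi^s\le(32\xi/r)^shy^{-n}.
$$
By \eqref{condH} this forces $r\le32/y^2$, a contradiction.
\end{proof}

Distinct fractions with denominators in $[Y,2Y]$ are at least $1/(4Y^2)$ apart. Hence only $O(1+T)$ elements of $\X$ can be near a given point and have $\log y$ in a given interval of length $T$.

Call a small solution $v$ \emph{crowded} if more than $n/4$ roots of $f$ lie within distance $r_v$ of $\zeta_v$. All these roots are near $v$. By Lemma \ref{diam} and the preceding remark, each root is near $\ll1+\Lambda(24)$ small solutions. Counting pairs, we find $\ll1+\Lambda(24)$ crowded solutions.

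Now let $v,v'$ be small and not crowded, with $\zeta_v=\zeta_{v'}=\zeta$ and $y\le y'$. By \eqref{G},
$$
m(\zeta,r_v)-m(\zeta,r_{v'})\le\tfrac14\log(r_v/r_{v'})=\tfrac12\log(y'/y).
$$
With \eqref{move}, this gives $\psi(v')\ge\psi(v)+\frac12\log(y'/y)-2\log133$. We have $\psi(v')<24$, and $\psi(v)\ge-5$ by \eqref{lowH}. Therefore $y'/y\ll1$. So each of the at most $4s+2$ points $\zeta$ accounts for $O(1)$ such solutions, and the proposition follows.

\section{Medium solutions, proof of Proposition \ref{pmed}}\label{secmed}

We first bound the range of $\psi$. If $M=M^*$, then $\frac1n\log M\le P+\lambda+2$ by \eqref{lowM}. If $n\ge2s$, then $\frac1n\log M\le\log2+2(P+\lambda+5)$ by \eqref{lowH}. So \eqref{stand} implies $L\le3(P+\lambda)$. Also
$$
y\max(|\xi_v-\alpha_i|,r_v)\le2|x|\max(1,|\alpha_i|),
$$
so $\psi(v)\le\log|x|+L$. Hence every medium solution satisfies
\begin{equation}\label{range}
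P\le\psi(v)\le QP,\qquad Q=6003\,n^2(1+\lambda/P).
\end{equation}
It suffices to show that there are $\ll s\log Q/\log n+\Sigma$ medium solutions.

\medskip\noindent
\textbf{Definition of concentrated and diffuse solutions.} Let $K=4n^{1/3}$. A medium solution $v$ is \emph{concentrated} if
\begin{equation}\label{conc}
G\big(\xi_v,r_v;K\psi(v)\big)\le\psi(v)/2,
\end{equation}
and \emph{diffuse} otherwise.

\subsection{Concentrated solutions}

\begin{lemma}\label{approx}
If $v$ is concentrated, there is $\zeta\in\mathcal Z$ with
\begin{equation}\label{app}
|\zeta-\xi_v|\le r_ve^{-K\psi(v)}.
\end{equation}
\end{lemma}

\begin{proof}
Put $r=r_ve^{-K\psi(v)}$. By \eqref{conc} and \eqref{Tin},
$$
m(\xi_v,r)\ge\lambda-\log y+\frac{\psi(v)}2\ge\frac1n\log|f(\xi_v)|+12.
$$
By Lemma \ref{interval}, each of $[\xi_v-r,\xi_v]$ and $[\xi_v,\xi_v+r]$ contains a point where $|f|>|f(\xi_v)|$. Strictly between these two points $f^2$ has a local minimum, and there $ff'$ vanishes.
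\end{proof}

\begin{lemma}\label{growth}
Let $v,v'$ be distinct concentrated solutions that satisfy \eqref{app} with the same $\zeta$. If $y\le y'$, then $\psi(v')\ge n^{1/3}\psi(v)$.
\end{lemma}

\begin{proof}
Write $\psi=\psi(v)$ and $T=\log(r_v/r_{v'})=2\log(y'/y)$. Lemma \ref{gap} and \eqref{app} give $T\ge2K\psi$. By \eqref{move}, \eqref{conc} and \eqref{app},
$$
G(\zeta,r_v;K\psi)\le\psi/2+2\log2\le\psi.
$$
Since $G/T$ is nonincreasing in $T$, it follows that $G(\zeta,r_v;T)\le T/K$. Using \eqref{move} again,
$$
\psi(v')-\psi\ge\frac T2-G(\zeta,r_v;T)-2\log2\ge(K-2)\psi-2\log2.
$$
Thus $\psi(v')\ge(K-2)\psi\ge n^{1/3}\psi$.
\end{proof}

By \eqref{range} and these two lemmas, there are at most $4s(1+3\log Q/\log n)$ concentrated solutions.

\subsection{Diffuse solutions}
Suppose that a diffuse solution $v$ exists. Since $r_v\le1\le|\xi_v|$, inequality \eqref{tur3} gives
$$
\frac{\psi(v)}2<\frac{sK}n\psi(v)+6\le\Big(\frac{sK}n+\frac14\Big)\psi(v).
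$$
Hence $s>n^{2/3}/16$, and in particular
\begin{equation}\label{Ks}
K\ll s/\log n.
\end{equation}

Fix $U=2^jP$ with $j\ge0$. Let $\mathfrak Y$ be the set of diffuse solutions with $U\le\psi(v)<2U$, and put $w_i(v)=\log^+(r_v/|\xi_v-\alpha_i|)$. By \eqref{G} and the failure of \eqref{conc},
\begin{equation}\label{mass}
\sum_{i=1}^n\min\big(2KU,w_i(v)\big)>\frac{nU}2\qquad(v\in\mathfrak Y).
\end{equation}
For fixed $i$, let $v_1,\dots,v_k$ be the elements of $\mathfrak Y$ with $w_i>0$, if there are any, ordered so that $y_1\le\dots\le y_k$. They are all near $\alpha_i$. Lemma \ref{gap} with $\zeta=\alpha_i$ gives $w_i(v_l)\le\log(y_{l+1}/y_l)$ for $l<k$. By Lemma \ref{diam} and $\Lambda(2U)\le2\Lambda(U)$,
$$
\sum_{v\in\mathfrak Y}\min\big(2KU,w_i(v)\big)\le2KU+\log(y_k/y_1)\ll KU+\Lambda(U).
$$
Summing over $i$ and comparing with \eqref{mass}, we obtain $|\mathfrak Y|\ll K+\Lambda(U)/U$.

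By \eqref{range}, only $O(\log Q)$ values of $j$ occur. So there are $\ll K\log Q+\Sigma$ diffuse solutions, and \eqref{Ks} completes the proof.

\section{Large solutions, proof of Proposition \ref{plarge}}\label{seclarge}

The argument is the standard one of \cite{BS}; we give it in order to check the uniformity in $h$. Let $v$ be large, let $X=|x|$, and let $\alpha$ be a root of $f$ closest to $\xi_v$. The other roots satisfy $|\xi_v-\alpha_j|\ge|\alpha-\alpha_j|/2$, so
$$
2^{1-n}|f'(\alpha)|\,|\xi_v-\alpha|\le hy^{-n}.
$$
From $|\alpha_i-\alpha_j|\le2\max(1,|\alpha_i|)\max(1,|\alpha_j|)$ we get
$$
1\le|D|^{1/2}\le2^{(n-1)(n-2)/2}M^{n-2}|f'(\alpha)|.
$$
Hence $|\xi_v-\alpha|\le e^{n^2L}y^{-n}$. Moreover $|x-\alpha y|\le h^{1/n}$, so $X\le My+h^{1/n}\le e^{nL}y$. Therefore
\begin{equation}\label{LM}
|\xi_v-\alpha|\le e^{2n^2L}X^{-n}\le X^{-n+0.001}.
\end{equation}
If $\alpha$ were not real, the same estimate for $D$, with the factor $\alpha-\bar\alpha$ kept apart, would give $|\operatorname{Im}\alpha|\ge2^{-n(n-1)/2}M^{1-n}\ge e^{-n^2L}$. This contradicts \eqref{LM}. So $\alpha$ is one of at most $2s$ real roots.

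Let $X_1\le\dots\le X_k$ be the values of $X$ at the large solutions belonging to one real root. By \eqref{LM}, $1/(X_lX_{l+1})\le2X_l^{-n+0.001}$. Hence
\begin{equation}\label{lgap}
X_{l+1}\ge X_l^{n/2}.
\end{equation}
In Proposition \ref{TS} take $t=\sqrt{2/(n+1/400)}$ and $\tau=t/10$. Then $2-nt^2=t^2/400$, and for $n\ge3$ we have
$$
\nu\le n-\tfrac14,\qquad\log(4e^B)\le401nL,\qquad\gamma^{-1}\le67n^2.
$$
For a large solution, $(4e^BX)^\nu\le e^{401n^2L}X^{n-1/4}<X^{n-0.001}$. So the proposition applies, by \eqref{LM}, and gives $\log X_k\le100n^2\log X_1$. With \eqref{lgap} we get $(n/2)^{k-1}\le100n^2$. Thus $k\ll1$, which proves Proposition \ref{plarge}.

\section{Forms with many solutions}\label{secex}

In this section $n$, $s$ and an integer $J$ are fixed, while a parameter $T$ or $A$ tends to infinity. The constants in $O(\cdot)$ and $\asymp$ may depend on the fixed data. Those in $\ll$ and $\gg$ remain absolute.

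\subsection{Sparse polynomials with prescribed roots}
For $\theta=(\theta_1,\dots,\theta_s)$, put
$$
g_\theta(z)=\sigma_{n-s}(z,\theta_1,\dots,\theta_s)\prod_{j=1}^s(z-\theta_j),
$$
where $\sigma_d$ is the sum of all monomials of degree $d$. By Newton's interpolation formula for $z^n$, the polynomial $g_\theta(z)-z^n$ has degree less than $s$. The coefficient of $z^k$ in $g_\theta$ is homogeneous of degree $n-k$ in $\theta$. If all $\theta_j$ are positive, then by Descartes' rule the coefficients of $1,z,\dots,z^{s-1}$ are all nonzero.

If the $\theta_j$ are distinct $n$-th roots of unity, then $g_\theta=z^n-1$. So the discriminant of $g_\theta$ is a nonzero polynomial in $\theta$. We fix distinct positive integers $c_1,\dots,c_s$ such that $g_c$ has nonzero discriminant.

Call an integer polynomial \emph{Eisenstein} if it satisfies Eisenstein's criterion at $2$. The polynomial
\begin{equation}\label{ex0}
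F(z,1)=4Tg_c(z)+z^n+2\qquad(T\in\mathbb N)
\end{equation}
is Eisenstein, and $\Delta\asymp H\asymp T$. The $s$ values $F(c_j,1)$ do not depend on $T$. So $\N(F,h)\ge s$ occurs in each of the ranges of Theorems \ref{thmD}(iii) and \ref{thmH}(ii).

For integers $J\ge1$ and $T\ge2$, define
\begin{equation}\label{chain}
y_k=T^{(n+1)^{k-1}},\qquad u_{jk}=c_j+\sum_{l=1}^k\frac1{y_l},\qquad\theta_j=u_{jJ}.
\end{equation}
The $sJ$ fractions $u_{jk}$, with $1\le j\le s$ and $1\le k\le J$, are distinct. The exact denominator of $u_{jk}$ is $y_k$, and $|u_{jk}-\theta_j|\le2y_k^{-n-1}$. Thus, for $k\le J$,
\begin{equation}\label{chain2}
y_k^n\prod_{i=1}^s|u_{jk}-\theta_i|=O(1/T),\qquad y_k^n\le y_{J+1}/T.
\end{equation}

\subsection{Proof of Theorem \ref{thmD}(iii)}
Let $J\ge0$ be the largest integer with $(n+1)^J<1/\varepsilon$. It suffices to find $s\max(1,J)$ solutions, and by \eqref{ex0} we may assume $J\ge1$.

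Take $\theta$ from \eqref{chain}. Change each of the $s+1$ nonzero coefficients of $y_{J+1}g_\theta$ by at most $2$, so as to get an Eisenstein polynomial $F(z,1)$. As $T\to\infty$ we have $F(z,1)/y_{J+1}\to g_c$, so $\Delta\asymp y_{J+1}$. By \eqref{chain2}, the fractions $u_{jk}$ give $sJ$ primitive solutions for some $h\asymp y_{J+1}/T$. Since $\varepsilon(n+1)^J<1$, we have $h\le\Delta^{1-\varepsilon}$ for large $T$. \qed

\subsection{Proof of Theorem \ref{thmH}(ii) and (iii)}

\begin{lemma}\label{shift}
Let $s<n$, and let $\theta_1,\dots,\theta_s$ lie in a fixed bounded interval $I$. For every large $A$ there are an integer $R$ and an irreducible form $F$ of degree $n$, with exactly $s+1$ nonzero coefficients, such that $H^{1-s/n}\asymp A$ and
\begin{equation}\label{val}
F(Rq+p,q)=O\Big(Aq^n\prod_{j=1}^s\Big|\frac pq-\theta_j\Big|+q^n\Big)\qquad(p/q\in I,\ q>0).
\end{equation}
\end{lemma}

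\begin{proof}
Choose an even $R>0$ with $R^{n-s}\asymp A$, and let $g=g_{(R+\theta_1,\dots,R+\theta_s)}$. The polynomial $g(R+u)$ is monic in $u$. For $s\le k<n$, its coefficient of $u^k$ is the even integer $\binom nkR^{n-k}$. So there is a real polynomial $\eta$ of degree less than $s$, with coefficients in $[-2,2]$, such that $g(R+u)+\eta(u)$ is Eisenstein.

Put $F(z,1)=g(z)+\eta(z-R)$. This is an irreducible integer polynomial involving only $1,z,\dots,z^{s-1},z^n$. For $k<s$, its coefficient of $z^k$ is $(\gamma_k+o(1))R^{n-k}$, where $\gamma_k\ne0$ is the corresponding coefficient of $g_{(1,\dots,1)}$. Hence $H\asymp R^n$. Finally, $g(R+u)=O(R^{n-s}\prod_j|u-\theta_j|)$ and $\eta(u)=O(1)$ on $I$, which gives \eqref{val}.
\end{proof}

Distinct reduced fractions $p/q$ give distinct primitive pairs $(Rq+p,q)$.

\begin{proof}[Proof of (ii)]
Since $n\ge2s$, the forms of Lemma \ref{shift} have $H^\rho=O(A^{2\rho})$. So $h\asymp A/\Omega$ eventually satisfies the upper bound in \eqref{rangeH}, provided that $\Omega/A^{2\rho}\to\infty$. It is enough to attain the two terms of \eqref{bH} separately.

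Suppose $J\ge1$ and $2\rho(n+1)^J<1$. Take $\theta$ from \eqref{chain}, $A=y_{J+1}$ and $\Omega=T$. By \eqref{chain2} and \eqref{val} we get $sJ$ solutions. Choosing $J$ maximal, or using \eqref{ex0} if there is no such $J$, we attain the first term.

If $\beta\ge1$, the second term is $\ll1+(s/n)\log(1/\rho)$, and the first term absorbs it. So let $0\le\beta<1$. Put $e_k=\sum_{0\le l<k}(1+\beta)^l$, and let $J\ge0$ be maximal with $8\rho e_J<1$. From $e_{J+1}\ge1/(8\rho)$ we get
$$
J+1\ge\frac1\beta\log\Big(1+\frac\beta{8\rho}\Big)\ge\frac1{8\beta}\log\Big(1+\frac\beta\rho\Big),
$$
with the limiting values when $\beta=0$. It suffices to find $J+1$ solutions, and we may assume $J\ge1$.

Define $\vartheta=[0;b_1,b_2,\dots]$, with convergents $p_k/q_k$, by the recursion $b_{k+1}=\lceil Tq_k^\beta\rceil$. Then $q_k\asymp T^{e_k}$ for $k\le J$, and $|\vartheta-p_k/q_k|\le1/(Tq_k^{2+\beta})$. Since $s(2+\beta)=n$,
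$$
q_k^n\,|\vartheta-p_k/q_k|^s\le T^{-s}.
$$
Apply Lemma \ref{shift} with all $\theta_j=\vartheta$ and $A=T^{s+ne_J}$, and take $\Omega=T^s$. The convergents with $0\le k\le J$ give $J+1$ solutions for some $h\asymp A/\Omega$. Finally $2\rho(s+ne_J)\le8\rho se_J<s$, so $\Omega/A^{2\rho}\to\infty$.
\end{proof}

\begin{proof}[Proof of (iii)]
Fix any $J\ge1$. Apply Lemma \ref{shift} with all $\theta_j=\sqrt2$, and put $Y=A^{1/(2s)}$. There are consecutive convergents $p/q$ and $p'/q'$ of $\sqrt2$ with $q\asymp q'\asymp Y$. The fractions
$$
\frac{p+kp'}{q+kq'}\qquad(1\le k\le J)
$$
are reduced and distinct. They have denominators $O(Y)$ and lie within $O(Y^{-2})$ of $\sqrt2$. By \eqref{val}, they give $J$ primitive pairs at which
$$
F=O(Y^n)=O\big(H^{\frac{n-s}{2s}}\big).
$$
The hypothesis on $\rho$ says exactly that $\frac{n-s}{2s}<1-\frac sn-\rho$. Hence $\N(F,H^{1-s/n-\rho})\ge J$ for large $A$.
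\end{proof}

\end{document}
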